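\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}

\begin{document}
\title{Dispersive Estimates for the Fibonacci Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
2020 AMS Subject Classification: 81Q10, 47B36, 37D20, 42A38\\
Key words: Schr\"odinger operators, quasicrystals, quantum dynamics, Fourier decay

\begin{abstract}
We prove that the unitary group of the Fibonacci Hamiltonian decays like a power of time as a map from $\ell^1$ to $\ell^\infty$, although its spectrum is purely singular continuous. The estimate holds for every coupling and every phase, with no average over time or phase.
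\end{abstract}

\section{Introduction}

This paper is about the decay of wavepackets in a one-dimensional quasicrystal. We work with the Fibonacci Hamiltonian, which acts on $\ell^2(\Z)$ by
\begin{equation}\label{oper}
[H_{\lambda,\theta}\psi](n)=\psi(n+1)+\psi(n-1)+\lambda\,\chi_{[1-\alpha,1)}(n\alpha+\theta \bmod 1)\,\psi(n).
\end{equation}
The rotation number is $\alpha=(\sqrt5-1)/2$, the coupling $\lambda$ is positive, and the phase $\theta$ lies in $[0,1)$.

The spectrum $\Sigma$ of \eqref{oper} does not depend on $\theta$. It is a Cantor set of measure zero \cite{s2}, and all spectral measures are singular continuous \cite{dkl}. Much is known about the distance that a wavepacket travels. Lower bounds follow from the continuity of the spectral measures with respect to Hausdorff measures \cite{dkl,jl,l}. Killip, Kiselev, and Last \cite{kkl} bounded the slow part of the wavepacket from above, and Damanik \cite{d} extended their bound to all phases and almost all rotation numbers. The fast part was bounded in \cite{dt}, and its time-averaged exponent was identified for every coupling in \cite{dgy}.

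Our concern is the height of the wavepacket at a given time. Continuity of the spectral measures controls it only in a time average, since the Fourier transform of a singular continuous measure need not tend to zero. Pointwise bounds, known as dispersive estimates, are available for free, periodic, and small analytic quasiperiodic potentials \cite{sk,dfy,bz}. In these cases the spectrum is absolutely continuous and one can use stationary phase. For \eqref{oper}, the closest result is due to Leclerc \cite{le}. He proved that the Fourier transform of the density of states measure, that is, the \emph{phase average} of the return amplitude, has power decay when $\lambda$ is \emph{small}. To our knowledge, it was not known for any individual phase that the return amplitude tends to zero.

Let $\{\delta_n\}$ be the standard basis of $\ell^2(\Z)$. We prove the following.

\begin{theorem}\label{main}
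For every $\lambda>0$ there are $C,\kappa>0$ such that
\begin{equation}\label{disp}
\left|\langle\delta_n,e^{-\ii tH_{\lambda,\theta}}\delta_m\rangle\right|\le C(1+|t|)^{-\kappa}
\end{equation}
for all $\theta\in[0,1)$, all $n,m\in\Z$, and all $t\in\R$.
\end{theorem}

\begin{coro}\label{cor}
Let $\lambda>0$, let $\kappa$ be as above, and put $q=2+2/\kappa$.\\
{\rm (a)} For every $\theta$, we have $\|e^{-\ii tH_{\lambda,\theta}}\psi\|_{L^q(\R,\ell^q)}\le C\|\psi\|_{\ell^2}$.\\
{\rm (b)} Let $P\ge q-1$. Every solution of $\ii\dot\psi=H_{\lambda,\theta}\psi\pm|\psi|^{P-1}\psi$ with sufficiently small $\ell^2$ norm scatters: $e^{\ii tH_{\lambda,\theta}}\psi(t)$ converges in $\ell^2$ as $t\to\infty$.\\
{\rm (c)} If $d>1/\kappa$, then for all phases $\theta_1,\dots,\theta_d$, the separable operator on $\ell^2(\Z^d)$ with factors $H_{\lambda,\theta_1},\dots,H_{\lambda,\theta_d}$ has purely absolutely continuous spectrum.
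\end{coro}

\noindent\textit{Remarks.} (a) Inequality \eqref{disp} is an $\ell^1\to\ell^\infty$ bound. It says that a wavepacket released from one site never refocuses, either there or anywhere else.\\[1mm]
(b) Taking $n=m$ and integrating over $\theta$ extends Leclerc's theorem on the density of states to all couplings.\\[1mm]
(c) We do not obtain an explicit value of $\kappa$. It cannot be chosen independently of $\lambda$.\\[1mm]
(d) We treat only the golden mean. Unlike the bound in \cite{d}, the estimate \eqref{disp} cannot be extended to almost every rotation number.\\[1mm]
(e) Deducing Fourier decay from nonconcentration of derivatives is an idea of Bourgain and Dyatlov \cite{bd}. We use the variant based on $L^2$-flattening due to Baker, Khalil, and Sahlsten \cite{bks}. As in \cite{le}, the nonlinearity comes from the Anosov cocycle \cite{hk} at a periodic point, and our use of it is related to \cite{tz}. The comparison of energy scales with norms of solutions goes back to \cite{jl,kkl}.\\[1mm]
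(f) There are three new steps. We obtain a two-sided product formula for the spectral measures of every phase (Proposition~\ref{measure}). We show that the off-diagonal spectral measures forget their past under renormalization (Lemma~\ref{forget}). Finally, we prove nonconcentration at every coupling, by a short holomorphic argument and an exact computation (Proposition~\ref{noncon} and Lemma~\ref{birk}).

\medskip

Section~2 describes the spectrum in terms of the trace map, and Section~3 does the same for the spectral measures. In Section~4 we show that the sizes of the pieces of the spectrum do not concentrate. Section~5 combines these results with the flattening theorem and proves Theorem~\ref{main}.

Throughout, $\lambda$ is fixed and $H=H_{\lambda,\theta}$. The constants $c,C>0$ and $\gamma\in(0,1)$, and those implied by $\asymp$ and $O(\cdot)$, depend only on $\lambda$ unless stated otherwise. They may change from line to line.

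\section{The Trace Map and the Structure of the Spectrum}

In this section we recall the hyperbolicity of the trace map, compute a normal form coefficient, and parametrize the small pieces of $\Sigma$ by holomorphic maps.

For a solution of $H\psi=z\psi$, write $\Psi(n)=(\psi(n+1),\psi(n))^t$, and let $M(n,m;z)$ be the transfer matrix taking $\Psi(m)$ to $\Psi(n)$. Put $s_0=0$, $s_1=1$, and $s_{k+1}=s_ks_{k-1}$. Let $M_k(z)$ be the transfer matrix across the potential $\lambda s_k$, so that $M_{k+1}=M_{k-1}M_k$. With $x_k=\tr M_k$ and $x_{-1}=2$, the points $p_k(z)=(x_{k+1},x_k,x_{k-1})$ form an orbit of the trace map
$$
T(X,Y,Z)=(XY-Z,X,Y)
$$
on the smooth complex surface
$$
S=\{X^2+Y^2+Z^2-XYZ=4+\lambda^2\}.
$$
This map preserves, up to sign, the nowhere vanishing area form $dX\wedge dY/(2Z-XY)$. Let $\Lambda$ be the set of real points of $S$ with bounded two-sided orbit. In the next theorem, part (a) is from \cite{cas,dg,can}, part (b) is from \cite{s1} together with (a), and part (c) is from \cite{dgy}, where all three are collected.

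\begin{theorem}\label{known}
{\rm (a)} $\Lambda$ is a locally maximal transitive hyperbolic set, homeomorphic to a Cantor set.\\
{\rm (b)} A real number $E$ lies in $\Sigma$ if and only if $(p_k(E))_{k\ge0}$ is bounded. The bound is uniform on $\Sigma$, and $p_0(E)$ then lies on the stable manifold of a point of $\Lambda$.\\
{\rm (c)} The line $p_0(\R)$ is transverse to these stable manifolds.
\end{theorem}

The next lemma is our only source of nonlinearity.

\begin{lemma}\label{birk}
There are a point $p_*\in\Lambda$ of period two and real-analytic coordinates $(\xi,\eta)$ centered at $p_*$ in which
$$
T^2(\xi,\eta)=\left(\xi W(\xi\eta),\,\eta/W(\xi\eta)\right),\qquad W(s)=\fm\,(1+\fa s+\cdots),
$$
with $\fm>1$ and $\fa\ne0$.
\end{lemma}

\begin{proof}
We use shear coordinates; compare \cite{cf}. Let $\varkappa>1$ solve $\varkappa-\varkappa^{-1}=\lambda$, and put $\omega_k=(\ii\varkappa)^{(-1)^k}$. For a solution of
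\begin{equation}\label{shear}
\sigma_{k+1}=\omega_k\,\sigma_{k-1}(\sigma_k+\sigma_k^{-1}),
\end{equation}
set $X_k=\sigma_k\sigma_{k+1}+(\sigma_k+\sigma_k^{-1})/\sigma_{k+1}$. In terms of $a=\sigma_k$, $b=\sigma_{k+1}$, $h=a+1/a$, and $\omega=\omega_k$, we have
\begin{align*}
X_{k-2}&=\omega a+\frac1{\omega a}+\frac{\omega h^2}{ab^2}, & X_{k-1}&=\frac b\omega+\frac{\omega h}{ab},\\
X_k&=ab+\frac hb, & X_{k+1}&=\frac{a(b^2+1)}\omega+\frac\omega a.
\end{align*}
Multiplying out, we find $X_{k+1}+X_{k-2}=X_kX_{k-1}$ and
\begin{gather*}
X_k^2+X_{k-1}^2-X_{k+1}X_{k-2}=-(\omega-\omega^{-1})^2=4+\lambda^2,\\
\frac{\partial(X_k,X_{k-1})}{\partial(\log a,\log b)}=X_{k+1}-X_{k-2}.
\end{gather*}
So $(X_{k+1},X_k,X_{k-1})$ is an orbit of $T$ on $S$.

The equations $\omega_k(\sigma_k^*+1/\sigma_k^*)=1$ have a purely imaginary $2$-periodic solution. It solves \eqref{shear} and gives a real point $p_*$ with $T^2p_*=p_*$. Since $T$ has no fixed point on $S$, the Jacobian above is nonzero there. Thus $(\sigma_0,\sigma_1)$ are holomorphic coordinates near $p_*$.

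Put $t_k=(\sigma^*_k-1/\sigma^*_k)/(\sigma^*_k+1/\sigma^*_k)$, so that $t_k^2=1-4\omega_k^2>1$. Replacing $\sigma_k^*$ by its inverse if necessary, we may assume $t_k>0$. With $D=t_0t_1$, we have
\begin{equation}\label{tdata}
t_0\ne t_1,\qquad D^2=25+4\lambda^2,\qquad t_0^2+t_1^2=D^2-15.
\end{equation}
For $\varrho_k=\log(\sigma_k/\sigma_k^*)$, the recursion \eqref{shear} becomes
$$
\varrho_{k+1}-\varrho_{k-1}=\log(\cosh\varrho_k+t_k\sinh\varrho_k)=t_k\varrho_k+e_k\varrho_k^2-\tfrac23t_ke_k\varrho_k^3+\cdots,
$$
where $e_k=(1-t_k^2)/2$. The multipliers of $T^2$ are $\fm^{\pm1}$, where $\fm>1$ and $\fm+\fm^{-1}=D+2$. Moser's theorem \cite{mo} on analytic area-preserving maps near a hyperbolic fixed point now gives the normal form. It remains to show that $\fa\ne0$.

Suppose $\fa=0$. Then, modulo terms of order four, the recursion has a solution
$$
\varrho_k=\sum c_k^{ij}\,(\xi\fm^{k/2})^i(\eta\fm^{-k/2})^j
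$$
with $2$-periodic coefficients and nondegenerate linear part. Put $d_1=\fm^{1/2}-\fm^{-1/2}$ and $d_2=\fm-\fm^{-1}$, so that $d_1^2=D$ and $d_2^2=D(D+4)$. After scaling $\xi$ and $\eta$, the linear terms are $c_k^{10}=\alpha_k$ and $c_k^{01}=(-1)^k\alpha_k$, where $\alpha_k=t_k^{-1/2}$ and $d_1\alpha_{k+1}=t_k\alpha_k$. The coefficients of $\xi\eta$ and $\xi^2$ give
$$
c_k^{11}=-(-1)^k\frac{2e_k}{t_k^2},\qquad c_k^{20}=\frac{t_{k+1}e_k/t_k+d_2e_{k+1}/t_{k+1}}{D(D+3)}.
$$
The coefficient of $\xi^2\eta$ gives
$$
d_1c^{21}_{k+1}-t_kc_k^{21}=2e_k\alpha_k\left(c_k^{11}+(-1)^kc_k^{20}-(-1)^k\right).
$$
Multiply by $\alpha_k$ and add the equations for $k=0,1$. The left-hand sides cancel, and so do the terms containing $d_2$. What remains is $\mathcal B(t_0)-\mathcal B(t_1)=0$, where
$$
\mathcal B(t)=-\frac{2D+5}{2D+6}\,\frac{(1-t^2)^2}{t^3}-\frac{1-t^2}{t}=\frac1{2D+6}\left(t+\frac{2D+4}t-\frac{2D+5}{t^3}\right).
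$$
But \eqref{tdata} yields
$$
\mathcal B(t_0)-\mathcal B(t_1)=\frac{(t_0-t_1)(D^2-25)}{2D^3}=\frac{2\lambda^2(t_0-t_1)}{D^3}\ne0,
$$
which is a contradiction.
\end{proof}

We next set up the usual graph transform in the complex domain. Fix a metric adapted to $\Lambda$. Around each point of $\Lambda$ choose a holomorphic chart of $S$, real on real points, whose coordinate vectors at the center are unit unstable and stable vectors. These charts can be chosen with uniform bounds. At $p_*$ we take the chart of Lemma~\ref{birk}, suitably scaled. Magnify all charts by the same large factor, so that the unit bidisc $\D^2$ represents a small neighborhood of the center.

Since $\Lambda$ is totally disconnected, it has a Markov partition into disjoint compact sets $\Lambda_i$ that are much smaller still. We call the indices $i$ \emph{symbols}. Give each symbol a chart $\pi_i$ centered in $\Lambda_i$, using $p_*$ as the center for the symbol $i_*$ that contains it. For an allowed transition $i\to i'$, the map $\pi_{i'}^{-1}T\pi_i$ is then $C^1$-close to a diagonal linear map that expands $\xi$ and contracts $\eta$. A \emph{string} is a finite admissible sequence of symbols. By Theorem~\ref{known}(a), every symbol leads to $i_*$, and has two different continuations of equal length, within a bounded number of steps.

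A \emph{horizontal disc} is the graph of a holomorphic function $u:\D\to\D$ with $|u'|\le1$. Given such a disc in the chart $i_1$ and a string $v=i_1\dots i_k$, the graph transform yields a horizontal disc $u_v$ in the chart $i_k$ and a univalent map $\phi_v:\D\to\D$ with
$$
T^{k-1}\pi_{i_1}\big(\phi_v(\zeta),u(\phi_v(\zeta))\big)=\pi_{i_k}(\zeta,u_v(\zeta)).
$$
For a single step, $|\phi_v'|\le\gamma$, the map $u\mapsto u_v$ is a contraction in the sup norm, and $u\mapsto\phi_v$ is Lipschitz. Because the expansion is strict, $\phi_v$ and $u_v$ extend with these properties to a fixed larger disc. Cauchy's estimates therefore turn sup-norm bounds into bounds on derivatives in $\D$.

\begin{lemma}\label{graph}
There are numbers $r(v)$ with $C^{-|v|}\le r(v)\le C\gamma^{|v|}$ such that the following holds for any two horizontal discs $u,\tilde u$ in the first chart of $v$.\\
{\rm (a)} $|\phi_v'|\asymp r(v)$ on $\D$, and $\|\phi_v-\tilde\phi_v\|_\infty\le C\|u-\tilde u\|_\infty$.\\
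{\rm (b)} Let $P,\tilde P$ be the points of the two discs that are mapped to $(\zeta,u_v(\zeta))$ and $(\zeta,\tilde u_v(\zeta))$. Then
$$
|u_v(\zeta)-\tilde u_v(\zeta)|\le Cr(v)\dist(P,\tilde P).
$$
If $\zeta$ and both discs are real, the two sides are comparable.
\end{lemma}

\begin{proof}
Let $r(v)$ be the value of $|\phi_v'(0)|$ for $u=0$. Part (a) follows from the one-step estimates by summing geometric series.

For (b), apply the graph transform for $T^{-1}$ to $\{\zeta\}\times\D$. This gives a nearly vertical disc through $P$ and $\tilde P$. At each of its points, $DT^{k-1}$ stretches horizontal vectors by a factor $\asymp1/r(v)$, by (a), and keeps them in the horizontal cone. Because of the invariant area form, its determinant in the charts has modulus $\asymp1$. Hence it shrinks the tangent vector of the vertical disc by a factor $\asymp r(v)$. Now integrate from $P$ to $\tilde P$. In the real case the mean value theorem also gives the lower bound.
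\end{proof}

Choose small neighborhoods $O_i$ of the sets $\Lambda_i$ with disjoint closures. By Theorem~\ref{known}(b), $p_k(E)$ approaches $\Lambda$ uniformly for $E\in\Sigma$. So from some level $k_0\ge3$ on, $p_k(E)$ lies in some $O_i$, and these symbols form an admissible sequence.

By Theorem~\ref{known}(c) and the inclination lemma, we may enlarge $k_0$ so that each $p_{k_0}(E)$ lies on a real horizontal disc in the chart of its symbol, and this disc is contained in the curve $p_{k_0}(\C)$. By compactness, finitely many pairs (symbol, disc) occur. We call them \emph{roots}. For large $k_0$ these discs are as close as we like to local unstable manifolds. Consequently, for each admissible continuation of a root, the unique point of its disc that follows the prescribed charts also visits the prescribed sets $O_i$. This point is real and has a bounded forward orbit, so it corresponds to an energy in $\Sigma$. In this way $\Sigma$ is identified with the set of roots followed by infinite admissible sequences.

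A \emph{word} $w$ of \emph{level} $j$ is a root followed by $j-k_0$ admissible symbols. Let $\Sigma_w$ be the set of energies whose code begins with $w$. If $i$ is the last symbol of $w$, the graph transform gives a horizontal disc $u_w$ and a univalent map $g_w:\D\to\C$, both real on the real axis, such that
$$
p_j(g_w(\zeta))=\pi_i(\zeta,u_w(\zeta)).
$$
Put $r_w=|g_w'(0)|$. We may assume that $g_w$ is univalent on a fixed larger disc, so Koebe's distortion estimates apply. We have
\begin{equation}\label{geom}
r_{wv}\asymp r_w\,r(v),\qquad \Sigma_w\subset g_w([-\tfrac14,\tfrac14]),\qquad \dist(\Sigma_w,\Sigma\setminus\Sigma_w)\ge cr_w.
\end{equation}
To see the last inequality, let $E\in\Sigma_w$ and $E'\in\Sigma$ with $|E-E'|<cr_w$. Then $p_k(E')$ lies on the same disc as $p_k(E)$, and very close to it, for $k_0\le k\le j$. So the roots and the symbols agree.

\section{Spectral Measures at an Arbitrary Phase}

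In this section we express the spectral measures of $H$ through matrix products along the code of the energy. All estimates are uniform in $\theta$ and in the sites involved.

By \cite{dl}, for each $j$ there is a unique partition of $\Z$ into \emph{blocks} $(b_\beta,b_{\beta+1}]$, $\beta\in\Z$, on which the potential reads $\lambda s_j$ or $\lambda s_{j-1}$. It arises from the partition of level $j+1$ by cutting each $s_{j+1}$ into $s_js_{j-1}$.

We need some classical facts about pairs $(A,B)$ in $\mathrm{SL}(2,\C)$ with $(\tr BA,\tr A,\tr B)\in S$; see \cite{g}. The commutator has trace $2+\lambda^2$, so $A$ and $B$ have no common eigenvector. The three traces determine the pair up to conjugacy, they define a submersion, and every real point of $S$ comes from a real pair. Moreover,
\begin{equation}\label{rigid}
\text{a matrix $F$ with $|\det F|=1$ that conjugates two bounded pairs is bounded.}
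\end{equation}
Indeed, otherwise a limit of $F/\|F\|$ would be an intertwiner of rank one, and its kernel would be an invariant line.

Since our charts are small, we can choose holomorphic pairs $(A_i(p),B_i(p))$ with traces $p$, real for real $p$, on a neighborhood of the chart $i$. Let $w$ be a word of level $j$ with last symbol $i$. On $g_w(\D)$ there is a holomorphic \emph{frame} $F_w(z)$, real for real $z$, with $\det F_w=\pm1$ and
$$
F_w^{-1}M_jF_w=A_i(p_j),\qquad F_w^{-1}M_{j-1}F_w=B_i(p_j).
$$
Because $M_{j+1}=M_{j-1}M_j$, we can arrange that $F_{wi'}=F_wD_{ii'}(p_j)$ for finitely many bounded holomorphic matrix functions $D_{ii'}$.

The \emph{coordinates} of a solution are the vectors $y_\beta=F_w^{-1}\Psi(b_\beta)$. They satisfy $y_{\beta+1}=W_\beta y_\beta$, where $W_\beta$ is $A_i(p_j)$ or $B_i(p_j)$ according to the type of the block. We say that a site $n$ has \emph{index} $\beta$ if $b_\beta\le n<b_{\beta+1}$, and we then put
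$$
Y_w(z)=Y_w^n(z)=M(n,b_\beta;z)F_w(z).
$$
Note that
\begin{equation}\label{step}
Y_{wi'}=Y_w\,D_{ii'}(p_j)\quad\text{or}\quad Y_{wi'}=Y_w\,A_i(p_j)D_{ii'}(p_j).
\end{equation}
Which case occurs depends only on $\theta$, $n$, and $j$.

\begin{lemma}\label{gram}
Let $w$ be a word of level $j$, $E\in\Sigma_w$, and $z\in g_w(\D)$.\\
{\rm (a)} Every solution of $H\psi=z\psi$ satisfies $\sum_{b_\beta<n\le b_{\beta+1}}|\psi(n)|^2\asymp|y_\beta|^2/r_w$.\\
{\rm (b)} The matrices $F_w(E)^{-1}F_w(z)$ and $Y_w(E)^{-1}Y_w(z)$ are bounded.\\
{\rm (c)} If $w=av$, then $r(v)\,\|Y_a(E)^{-1}Y_w(E)\|^2\le C\gamma^{|v|}$.
\end{lemma}

\begin{proof}
Let $Q_j(y)$ be the sum of $|\psi|^2$ over a block $s_j$ with initial coordinates $y$, and let $q_j(z)$ be the norm of this Hermitian form. Changes of frame between consecutive levels are bounded and $s_{j-1}$ is a prefix of $s_j$, so $q_{j+1}\asymp q_j$. Since $s_{j+3}=s_js_{j-1}s_js_js_{j-1}$, we have, after a bounded change of frame on the left,
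$$
Q_{j+3}(y)\ge Q_j(y)+Q_j(BAy)+Q_j(ABAy).
$$
For $y\ne0$, no line contains all three vectors on the right, as it would be invariant under $A$ and $B$. By compactness, the right-hand side is at least $cq_j|y|^2$. Hence $Q_j(y)\asymp q_j|y|^2$, and the same holds for blocks $s_{j-1}$. The first few levels are covered by compactness.

Now write $q=q_j(E)$ and $F=F_w(E)$. Within a block, define $\Gamma_n$ by
$$
M(n,b_\beta;z)F=M(n,b_\beta;E)F\,\Gamma_n.
$$
Then $\Gamma_n=(I+(z-E)N_n)\Gamma_{n-1}$. Here $N_n$ is nilpotent, and its norm is the squared norm of the functional $y_\beta\mapsto\psi(n)$ at energy $E$. Thus $\sum\|N_n\|\le2q$, and for all $z\in\C$,
\begin{equation}\label{gronwall}
\|\Gamma_n^{\pm1}-I\|\le e^{2q|z-E|}-1.
\end{equation}
In particular, $1/r_w\asymp|p_j'(E)|\le Cq$.

For the reverse inequality, put $\fq(y)=\im\big((Fy)_1\overline{(Fy)_2}\big)=\pm\im(y_1\overline{y_2})$. If $W$ is the transfer matrix of a block at energy $z$, written in the frame $F$, then Green's identity gives
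\begin{equation}\label{green}
\fq(Wy)-\fq(y)=\im z\sum_{\text{block}}|\psi(n)|^2.
\end{equation}
Take $z=E+\ii\varepsilon/q$ with a small constant $\varepsilon$. By \eqref{gronwall}, the right-hand side is at least $c|y|^2\ge c\,\fq(y)$. The matrix $M_{j+K}(z)$ is conjugate to a product of at least $K$ such matrices $W$, so its spectral radius is at least $(1+c)^{K/2}$. For a large constant $K$, it follows that $p_{j+K}(z)$ lies outside all charts. So $z\notin g_{w'}(\D)$, where $w'$ is the word of level $j+K$ with $E\in\Sigma_{w'}$. This gives $\varepsilon/q\ge cr_{w'}\ge cr_w$.

We have shown that $q\asymp1/r_w$. For $z\in g_w(\D)$, the matrices $\Gamma_n$ are therefore bounded, and so is the pair $F^{-1}(M_j(z),M_{j-1}(z))F$. Now \eqref{rigid} gives (b). It follows that $q_j(z)\asymp q$, which proves (a).

By (a), a solution has comparable mass on adjacent blocks. Every block of level $k+2$ contains at least two blocks of level $k$. So each of these carries at most a fraction $1-c$ of the mass of the larger block. Apply this to the nested blocks that contain the site $n+1$. If the solution has coordinates $y$ on the block of level $j$, it has coordinates $Y_a^{-1}Y_wy$ on the block at the level of $a$. Hence $|Y_a^{-1}Y_wy|^2/r_a\le C\gamma^{|v|}|y|^2/r_w$, which is (c).
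\end{proof}

Let $G^{n,m}(z)$ and $\mu^{n,m}$ be the $2\times2$ matrices of elements of the resolvent $(H-z)^{-1}$ and of the spectral resolution of $H$, with rows indexed by $\delta_{n+1},\delta_n$ and columns by $\delta_{m+1},\delta_m$. On $\ell^2(\Z,\C^2)$, define the renormalized operator
$$
(\cL_w(\zeta)y)_\beta=y_\beta-W_{\beta-1}y_{\beta-1},
$$
with the matrices $W_\beta$ evaluated at $\pi_i(\zeta,u_w(\zeta))$. Let $J(f_1,f_2)^t=(f_2,-f_1)^t$.

\begin{lemma}\label{resolvent}
For $\zeta\in\D\setminus\R$, we have $\|\cL_w(\zeta)^{-1}\|\le C/|\im\zeta|$. If $n,m$ have indices $\beta,\beta'$ and $z=g_w(\zeta)$, then
\begin{equation}\label{gformula}
G^{n,m}(z)=\pm Y_w^n(z)\,\cL_w(\zeta)^{-1}(\beta,\beta')\,J\,Y_w^m(z)^t+\text{a polynomial in }z.
\end{equation}
If $E\in\Sigma_w$, $\eta=c_0r_w$ with a small constant $c_0$, and $f\in\R^2$, then
\begin{equation}\label{img}
\im f^tG^{n,n}(E+\ii\eta)f\asymp|Y_w^n(E)^tf|^2.
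\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{gram}(b), we may pass to the constant frame $F_w(E)$. Since $|\im z|\asymp r_w|\im\zeta|$, the right-hand side of \eqref{green} has a fixed sign and modulus $\asymp|\im\zeta||y|^2$. Summing over the blocks, we get $c|\im\zeta|\,\|y\|^2\le C\|y\|\,\|\cL_wy\|$ for $y\in\ell^2$.

Let $\psi=(H-z)^{-1}(f_1\delta_{m+1}+f_2\delta_m)$. It agrees with a solution $\psi^-$ on $(-\infty,m]$ and with a solution $\psi^+$ on $[m+1,\infty)$, and $\Psi^+(m)-\Psi^-(m)=Jf$. Let $y$ consist of the coordinates of $\psi^-$ at indices below $\beta'$, and those of $\psi^+$ at the remaining indices. Then $y\in\ell^2$, and $\cL_wy$ is supported at $\beta'$, with value
$$
(Y_w^m)^{-1}Jf=\pm J(Y_w^m)^tf.
$$
So $\cL_w$ has dense range, and the first claim follows. Moreover, $\Psi(n)=Y_w^ny_\beta$, up to a polynomial correction when $\beta=\beta'$. This is \eqref{gformula}.

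For $z=E+\ii\eta$, both $\cL_w$ and its inverse are bounded, so $\|y\|\asymp|(Y_w^m)^tf|$. By Lemma~\ref{gram}(a), $\|\psi\|^2\asymp\|y\|^2/r_w$. (The block of index $\beta'$ contributes at most a constant times its two neighbors.) Finally, $\im f^tG^{m,m}f=\eta\|\psi\|^2$. Together with Lemma~\ref{gram}(b), this proves \eqref{img}.
\end{proof}

\begin{prop}\label{measure}
For every word $w$, every $E\in\Sigma_w$, and every $f\in\R^2$,
$$
f^t\mu^{n,n}(\Sigma_w)f\asymp r_w\,|Y_w^n(E)^tf|^2.
$$
\end{prop}

\begin{proof}
Let $\mu=f^t\mu^{n,n}f$, $\eta=c_0r_w$, and $\mathcal P(s)=\int((x-E)^2+s^2)^{-1}d\mu(x)$. By \eqref{img}, we have to show that $\mu(\Sigma_w)\asymp\eta^2\mathcal P(\eta)$. The upper bound is clear from \eqref{geom}.

Let $w'$ be the word that is $K$ levels below $w$ and has $E\in\Sigma_{w'}$, and put $\eta'=c_0r_{w'}$. By Lemma~\ref{gram}(c),
$$
|Y_{w'}^tf|^2\ge\|Y_w^{-1}Y_{w'}\|^{-2}|Y_w^tf|^2\ge c\gamma^{-K}\frac{\eta'}\eta\,|Y_w^tf|^2.
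$$
So \eqref{img} gives $\mathcal P(\eta')\ge c\gamma^{-K}\mathcal P(\eta)$. On the other hand, the separation in \eqref{geom} gives $\mathcal P(\eta')\le\mu(\Sigma_w)/\eta'^2+C\mathcal P(\eta)$. For a large constant $K$, we conclude that $\mu(\Sigma_w)\ge\eta'^2\mathcal P(\eta)\ge c\eta^2\mathcal P(\eta)$.
\end{proof}

Put $\rho(w)=\rho^n(w)=\tr\mu^{n,n}(\Sigma_w)$. For each word $a$, fix $E_a\in\Sigma_a$ and define a positive measure on $\Sigma_a$ by
$$
\rho_a=\rho_a^n=r_a^{-1}\tr\left(Y_a(E_a)^{-1}\mu^{n,n}\,(Y_a(E_a)^t)^{-1}\right).
$$
We abbreviate $\rho_a(\Sigma_{av})$ to $\rho_a(v)$. By Proposition~\ref{measure} and Lemma~\ref{gram}(b),
\begin{equation}\label{weights}
\rho(w)\asymp r_w\|Y_w\|^2,\qquad \rho_a(v)\asymp r(v)\,\|Y_a^{-1}Y_{av}\|^2,
\end{equation}
where the matrices may be evaluated at any energy in $\Sigma_w$ and $\Sigma_{av}$, respectively.

\begin{lemma}\label{product}
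{\rm (a)} $\rho_a(\Sigma_a)\asymp1$, $\rho_a(v)\le C\gamma^{|v|}$, and $\rho_a(vi)\ge c\rho_a(v)$ whenever $avi$ is a word.\\
{\rm (b)} $\rho(av)\le C\rho(a)\rho_a(v)$.\\
{\rm (c)} If $a,a'$ have the same level and the same last symbol, then $\rho_a(v)\asymp\rho_{a'}(v)$.
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from \eqref{weights}, \eqref{step}, and Lemma~\ref{gram}(c).

For (c), let $l$ be the common level. Take $E\in\Sigma_{av}$ and $E'\in\Sigma_{a'v}$ whose codes agree from level $l$ on. Let $v_k$ be the prefix of $v$ of length $k$, and put $\Pi_k=Y_a(E)^{-1}Y_{av_k}(E)$. Define $\Pi_k'$ in the same way from $a'$ and $E'$. By Lemma~\ref{graph}, the points $p_{l+k}(E)$ and $p_{l+k}(E')$ are $O(r(v_k))$ apart, and hence so are the corresponding factors in \eqref{step}. Therefore,
$$
\Pi_{k+1}'\Pi_{k+1}^{-1}=\Pi_k'\Pi_k^{-1}\left(I+O\big(r(v_k)\|\Pi_k\|^2\big)\right)=\Pi_k'\Pi_k^{-1}\left(I+O(\gamma^k)\right)
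$$
by Lemma~\ref{gram}(c). So $\Pi_k'\Pi_k^{-1}$ is bounded. Its determinant is one, and we get $\|\Pi_k'\|\asymp\|\Pi_k\|$. Now use \eqref{weights}.
\end{proof}

\section{Nonconcentration of the Length Scales}

In this section we show that only a small part of the spectral measure is carried by words with nearly the same value of $r_w$. To do so, we compare two words that end in the same way.

Let $a,a'$ be words of the same level, and let $v$ be a nonempty string that can follow both. Define
$$
\Delta_v=\log\left(\pm g_{av}'/g_{a'v}'\right),\qquad N_v=r_a\Delta_v'/g_{av}',
$$
with sign and branch chosen so that $\Delta_v$ is real on the real axis. Thus
$$
\Delta_v(0)=\log r_{av}-\log r_{a'v},\qquad |\Delta_v'|\asymp r(v)|N_v|.
$$

\begin{lemma}\label{zyg}
On $\D$, we have $|N_v|\le C|v|$ and $|N_v'|\le C$. If $g_{avv'}=g_{av}\circ\phi$, then $|\Delta_{vv'}-\Delta_v\circ\phi|\le Cr(v)$, uniformly in $v'$.
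\end{lemma}

\begin{proof}
For a single symbol $i$, write $g_{avi}=g_{av}\circ\phi$ and $g_{a'vi}=g_{a'v}\circ\tilde\phi$. By Lemma~\ref{graph}, $\phi-\tilde\phi=O(r(v))$. Hence, by Koebe's and Cauchy's estimates, the function
$$
\Delta_{vi}-\Delta_v\circ\phi=\log\frac{g_{a'v}'\circ\phi}{g_{a'v}'\circ\tilde\phi}+\log\frac{\phi'}{\tilde\phi'}
$$
is $O(r(v))$ in $C^2(\D)$. Summing over the symbols of $v'$ gives the last claim. It also follows that $N_{vi}-N_v\circ\phi$ is bounded in $C^1(\D)$. For $|v|=1$, $N_v$ itself is bounded in $C^1(\D)$. Since $|\phi'|\le\gamma$, the first two claims follow by induction.
\end{proof}

\begin{lemma}\label{porous}
There is a constant $K$ with the following property. Suppose that the last symbols of $a$ and $a'$ differ. Then every $v$ as above has a continuation $v'$ of length $K$ such that
$$
|\Delta_{vv'v''}(0)|\ge c\,r(v)
$$
for all further continuations $v''$.
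\end{lemma}

\begin{proof}
Extend $v$ by a bounded number of symbols to a string $v_1$ that ends in $i_*$. Let $\mathsf p$ be the string of length two that follows the orbit of $p_*$ back to $i_*$. For a string $x$ ending in $i_*$, put $h_x=u_{ax}(0)-u_{a'x}(0)$.

The two points defining $h_x$ lie on the stable axis of $p_*$. So they come from energies whose codes are $ax\mathsf{pp}\dots$ and $a'x\mathsf{pp}\dots$. At the level of $a$, the orbits of these energies are in different sets $O_i$, and thus a definite distance apart. Lemma~\ref{graph}(b) now gives $|h_x|\asymp r(x)$.

By Lemma~\ref{birk}, the map $\phi$ with $g_{ax\mathsf p}=g_{ax}\circ\phi$ is the inverse of
$$
\xi\mapsto\xi\,W(\xi u_{ax}(\xi))=\fm\xi+\fm\,\fa\,u_{ax}(0)\,\xi^2+\cdots.
$$
So $\phi(0)=0$, $\phi'(0)=1/\fm$, and $\phi''(0)/\phi'(0)=-2\fa\,u_{ax}(0)/\fm$. The same formulas hold with $a'$ in place of $a$. Since $h_{x\mathsf p}=h_x/\fm$, we obtain
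$$
\frac{\Delta'_{x\mathsf p}(0)}{h_{x\mathsf p}}=\frac{\Delta_x'(0)}{h_x}-2\fa.
$$
Let $K_1$ be a large integer. As $\fa\ne0$, one of the strings $v_1$ and $v_1\mathsf p^{K_1}$, call it $x$, satisfies $|N_x(0)|\ge cK_1$. By Lemma~\ref{zyg}, $|\Delta_x'|\ge(cK_1-C)\,r(x)$ on $(-1,1)$.

Choose two different continuations of $x$, of equal and bounded length, whose maps $\phi$ send $(-1,1)$ to intervals at distance at least $c$ from each other. This is possible by \eqref{geom} and because these intervals shrink exponentially. The constants here do not depend on $K_1$. Since $\Delta_x$ is monotone, we have $|\Delta_x|\ge(cK_1-C)\,r(x)$ throughout one of the two intervals. Let $x'$ be the corresponding continuation. By Lemma~\ref{zyg},
$$
|\Delta_{xx'v''}(0)|\ge(cK_1-C)\,r(x)
$$
for all $v''$. Fix $K_1$ so that the bracket is positive. Then $xx'$ extends $v$ by a bounded number of symbols, and we may prolong this extension to a fixed length $K$.
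\end{proof}

For a string $e$, let $\rho_j^*(e)$ be the maximum of $\rho_a(e)$ over all $a$ for which $ae$ is a word of level $j$. By Lemma~\ref{product}(a) and (c),
\begin{equation}\label{star}
\sum_{|e|=l}\rho_j^*(e)\le C\quad\text{for every } l.
\end{equation}

\begin{prop}\label{noncon}
There is $\delta>0$ such that the following holds. Let $I$ be an interval of length $\sigma<1$, and let $e$ be a string with $j-k_0-|e|\ge\log(1/\sigma)$. Then the words $w$ of level $j$ that end in $e$ and have $\log r_w\in I$ satisfy
$$
\sum_w\rho(w)\le C\sigma^\delta\rho_j^*(e).
$$
\end{prop}

\begin{proof}
We may assume that $\sigma$ is small. Let $L$ be the largest multiple of $K$ below $c_1\log(1/\sigma)$, where $c_1<1/2$ is a small constant. Write $w=abe$ with $|b|=L$. It suffices to treat the words $a$ with a given last symbol. Let $a_*$ be one of them, and put $Z_a=\{b:\log r_{abe}\in I\}$. By Lemma~\ref{product}, $\rho(abe)\le C\rho(a)\rho_{a_*}(b)\rho_j^*(e)$. So we need to bound $\mathcal S=\sum_a\rho(a)\rho_{a_*}(Z_a)$. The Cauchy--Schwarz inequality in the variable $b$ gives
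$$
\mathcal S^2\le C\sum_{a,a'}\rho(a)\rho(a')\,\rho_{a_*}(Z_a\cap Z_{a'}).
$$

By Lemma~\ref{product}(a) and (b), the words $a'$ with a prescribed suffix of length $L$ have total weight $O(\gamma^L)$. Hence the pairs that share their last $L$ symbols contribute $O(\gamma^L)$.

Any other pair has the form $a=a_0v_0$, $a'=a_0'v_0$, where $1\le|v_0|<L$ and the last symbols of $a_0,a_0'$ differ. Form $\Delta$ with $a_0,a_0'$. If $b\in Z_a\cap Z_{a'}$, then $|\Delta_{v_0be}(0)|\le\sigma$. If $c_1$ is small, then $c\,r(v)>\sigma$ for all strings with $|v|\le2L$. So by Lemma~\ref{porous}, every continuation of $v_0$ of length $0,K,\dots,L-K$ has an extension by $K$ symbols with which no $b\in Z_a\cap Z_{a'}$ begins. By Lemma~\ref{product}(a), each of these $L/K$ steps removes a fixed fraction of the remaining mass. Thus $\rho_{a_*}(Z_a\cap Z_{a'})\le C(1-c)^{L/K}$. Both contributions are bounded by a positive power of $\sigma$.
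\end{proof}

\section{Application of the Flattening Theorem}

In this section we prove Theorem~\ref{main}. The additive combinatorics enters through the following result. It is obtained by iterating \cite[Theorem~1.1]{rs} for the $L^2$ norm; see also \cite{kh}. We write $B(x,r)$ for the interval of radius $r$ around $x$.

\begin{theorem}[Rossi, Shmerkin]\label{flat}
Given $N>1$ and $\varepsilon>0$, there are $k$ and $C$, depending only on $N$ and $\varepsilon$, with the following property. Let $\nu$ be a probability measure on $[-N,N]$ whose support has diameter at least $1/N$. Suppose that
$$
\nu(B(x,r))\le(1-1/N)\,\nu(B(x,Nr))
$$
whenever $B(x,Nr)$ does not contain the support. Then, for all $r>0$,
$$
(\nu^{*k}\times\nu^{*k})\{(x,x'):|x-x'|\le r\}\le Cr^{1-\varepsilon}.
$$
\end{theorem}

Fix $n$ and $m$. For a word $w$, put $\tilde g_w=(g_w-g_w(0))/g_w'(0)$ and $K_w=g_w^{-1}(\Sigma_w)$. Let $\nu_w$ be $(2\pi\ii)^{-1}$ times the jump of $\cL_w(\zeta)^{-1}(\beta,\beta')J$ across $(-1,1)$, in the sense of distributions, where $\beta,\beta'$ are the indices of $n,m$. By \eqref{gformula} and Stone's formula, $\nu_w$ is a matrix-valued measure, and
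\begin{equation}\label{stone}
d\mu^{n,m}(g_w(\zeta))=\pm g_w'(\zeta)\,Y_w^n(g_w(\zeta))\,d\nu_w(\zeta)\,Y_w^m(g_w(\zeta))^t.
\end{equation}
Define
$$
\hat\nu_w(\tau)=\int_{K_w}e^{-\ii\tau\tilde g_w}\,d\nu_w,\qquad \Phi_w(\tau)=\int_\R\frac{\|\hat\nu_w(\tau')\|}{(1+|\tau-\tau'|)^2}\,d\tau'.
$$
Note that $\Phi_w(\tau)\asymp\Phi_w(\tau')$ for $|\tau-\tau'|\le1$.

\begin{lemma}\label{moment}
The total variation of $\nu_w$ on $K_w$ is bounded. For every $\varepsilon>0$, there are $k$ and $C_\varepsilon$ such that $\int_{-R}^R\Phi_w^{2k}\le C_\varepsilon R^\varepsilon$ for all $w$ and all $R\ge1$.
\end{lemma}

\begin{proof}
By \eqref{stone}, Lemma~\ref{gram}(b), and the Cauchy--Schwarz inequality for spectral measures, the entries of $\nu_w$ on $K_w$ are dominated by the pullback under $g_w$ of $C(\rho_w^n+\rho_w^m)$. This measure has total mass $\asymp1$. Let $\nu$ be its normalization, written in the variable $\tilde g_w$. This variable is an affine function of the energy.

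We claim that $\nu$ satisfies the hypotheses of Theorem~\ref{flat} with a uniform $N$. Let $K_2$ be such that every word has two continuations of length $K_2$. By \eqref{geom}, the support has diameter $\asymp1$. Suppose that $B(x,r)$ meets the support but $B(x,Nr)$ does not contain it. Take the smallest piece $\Sigma_{wv}$ that contains a given point of this intersection and has $r_{wv}/r_w\ge C_1r$, where $C_1$ is a large constant. For $N$ large, such a piece exists and lies in $B(x,Nr)$. By \eqref{geom}, the part of the support in $B(x,r)$ lies in a single piece $\Sigma_{wvv'}$ with $|v'|=K_2$. By Lemma~\ref{product}(a), another such piece carries a fixed fraction of the mass of $\Sigma_{wv}$. This proves the claim.

Choose an integrable $\varphi\ge\chi_{[-1,1]}$ whose Fourier transform is supported in $[-1,1]$. Expand $\int\varphi(\tau/R)|\cdot|^{2k}d\tau$ for each entry of $\hat\nu_w$, and use the domination. We get
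$$
\int_{-R}^R\|\hat\nu_w\|^{2k}\le C_\varepsilon R\,(\nu^{*k}\times\nu^{*k})\{|x-x'|\le1/R\}\le C_\varepsilon R^\varepsilon.
$$
The bound for $\Phi_w$ follows by Jensen's inequality. The range $|\tau'|>2R$ contributes only a constant, since $\hat\nu_w$ is bounded.
\end{proof}

\begin{lemma}\label{forget}
Let $w,w'$ be words of the same level that end in the same sufficiently long string $e$. Let $R\ge1$, and suppose that $\tau=tg_w'(0)$ satisfies $|\tau|\le R$. Then
$$
\left\|\int_{\Sigma_w}e^{-\ii tE}\,d\mu^{n,m}(E)\right\|\le C\big(\rho^n(w)+\rho^m(w)\big)\big(\Phi_{w'}(\tau)+R^3|e|\,r(e)\big).
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{graph}, $\|\cL_w(\zeta)-\cL_{w'}(\zeta)\|\le Cr(e)$. So the resolvent identity and Lemma~\ref{resolvent} give
$$
\|\cL_w(\zeta)^{-1}-\cL_{w'}(\zeta)^{-1}\|\le Cr(e)/|\im\zeta|^2.
$$
Let $f$ be a smooth function supported in $[-\frac12,\frac12]$. It has an extension $\tilde f$, compactly supported in $\D$, with $|\bar\partial\tilde f(\zeta)|\le C\|f\|_{C^3}|\im\zeta|^2$. Stokes' formula then yields
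\begin{equation}\label{hs}
\left\|\int f\,d(\nu_w-\nu_{w'})\right\|\le Cr(e)\|f\|_{C^3}.
\end{equation}
Moreover, $\log(\tilde g_w'/\tilde g_{w'}')=\Delta_e-\Delta_e(0)$, so that Lemma~\ref{zyg} gives
\begin{equation}\label{gclose}
\|\tilde g_w-\tilde g_{w'}\|_\infty\le C|e|\,r(e).
\end{equation}

By Lemma~\ref{graph}, the sets $K_w$ and $K_{w'}$ are at Hausdorff distance $O(r(e))$. In view of \eqref{geom}, there is a cutoff function $h$, supported in $[-\frac12,\frac12]$ and bounded in $C^3$, that equals one on $K_w\cup K_{w'}$ and vanishes on the rest of the supports of $\nu_w$ and $\nu_{w'}$.

By \eqref{stone}, each entry of the integral in question is, up to a factor of modulus one, a sum of four terms $\int e^{-\ii\tau\tilde g_w}h\,b\,d\nu_w^{(ij)}$. Here $b$ is the product of $g_w'$ with an entry of $Y_w^n\circ g_w$ and an entry of $Y_w^m\circ g_w$. It is holomorphic on $\D$, and by Lemma~\ref{gram}(b) and \eqref{weights} it is bounded by $C(\rho^n(w)+\rho^m(w))$. Using \eqref{hs} and then \eqref{gclose}, we replace $\nu_w$ by $\nu_{w'}$ and $\tilde g_w$ by $\tilde g_{w'}$. This produces the stated error term. Finally, as a function of $\tilde g_{w'}$, the amplitude $hb$ has a Fourier transform bounded by $C\|b\|_\infty(1+|\tau'|)^{-2}$. This produces the term $\Phi_{w'}(\tau)$.
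\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By complex conjugation and unitarity, it is enough to consider large positive $t$. Put $R=t^{\varepsilon_0}$, where $\varepsilon_0>0$ is small. Let $\mathcal W$ be the set of minimal words with $tr_w\le R$. The sets $\Sigma_w$, $w\in\mathcal W$, partition $\Sigma$. The numbers $\tau_w=tg_w'(0)$ satisfy $cR\le|\tau_w|\le R$, and the levels of these words lie between $c\log t$ and $C\log t$.

Choose $l\le C\log R$ such that $R^3l\,r(e)\le R^{-1}$ for all strings $e$ of length $l$. Fix $\varepsilon_0$ so small that every level $j$ occurring in $\mathcal W$ satisfies $j-k_0-l\ge\log R$. Let $\mathcal W_{j,e}$ consist of the words in $\mathcal W$ of level $j$ that end in the string $e$ of length $l$. From each nonempty $\mathcal W_{j,e}$ select one word $w'$, and write $\Phi_{j,e}=\Phi_{w'}$. By Lemma~\ref{forget},
$$
\left|\langle\delta_n,e^{-\ii tH}\delta_m\rangle\right|\le\frac CR+C\sum_{j,e}\ \sum_{w\in\mathcal W_{j,e}}\big(\rho^n(w)+\rho^m(w)\big)\,\Phi_{j,e}(\tau_w).
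$$

Let $\rho$ stand for $\rho^n$ or $\rho^m$. If $\tau_w$ lies in a given unit interval, then $\log r_w$ lies in an interval of length $C/R$. By Proposition~\ref{noncon}, the words in $\mathcal W_{j,e}$ with this property have total weight at most $CR^{-\delta}\rho_j^*(e)$. Take $k$ from Lemma~\ref{moment} with $\varepsilon=\delta/2$. Summing over unit intervals, we find
$$
\sum_{w\in\mathcal W_{j,e}}\rho(w)\,\Phi_{j,e}(\tau_w)^{2k}\le CR^{-\delta}\rho_j^*(e)\int_{-2R}^{2R}\Phi_{j,e}^{2k}\le CR^{-\delta/2}\rho_j^*(e).
$$
Now sum over $e$, using \eqref{star}, and over the $O(\log t)$ values of $j$. Since $\sum_{w\in\mathcal W}\rho(w)=2$, H\"older's inequality gives
$$
\left|\langle\delta_n,e^{-\ii tH}\delta_m\rangle\right|\le CR^{-1}+C\left(R^{-\delta/2}\log t\right)^{1/(2k)}.
$$
No constant depends on $\theta$, $n$, or $m$. Since $R=t^{\varepsilon_0}$, this proves \eqref{disp}.
\end{proof}

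\begin{proof}[Proof of Corollary~\ref{cor}]
The exponent $q>2$ satisfies $1/q=\kappa(1/2-1/q)$. Hence (a), its dual, and the inhomogeneous estimate from $L^{q'}\ell^{q'}$ to $L^q\ell^q$ follow from \eqref{disp} by \cite[Theorem~1.2]{kt}.

In (b), the $\ell^2$ norm $\epsilon$ of the solution is conserved. Let $X$ be its norm in $L^q([0,t],\ell^q)$. The nonlinear term has norm at most $\epsilon^{P-q+1}X^{q-1}$ in $L^{q'}([0,t],\ell^{q'})$. So $X\le C\epsilon+C\epsilon^{P-q+1}X^{q-1}$, and by continuity $X\le2C\epsilon$ for all $t$ if $\epsilon$ is small. By the dual of (a), the Duhamel integral for $e^{\ii tH}\psi(t)$ converges in $\ell^2$.

In (c), the spectral measure of each basis vector has a Fourier transform that is $O((1+|t|)^{-d\kappa})$. This is integrable, so the measure has a continuous density.
\end{proof}

We close by explaining Remarks (c) and (d). A measure whose Fourier transform is $O(|t|^{-\kappa})$ cannot be supported on a set of Hausdorff dimension less than $\min\{1,2\kappa\}$. The dimension of $\Sigma$ is $O(1/\log\lambda)$ as $\lambda\to\infty$ \cite{degt}. Thus $\kappa$ must tend to zero in this limit.

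Next, for any rotation number, a bound of the form \eqref{disp} can be integrated over $\theta$, and it then implies that the integrated density of states is H\"older continuous. At large coupling, Munger \cite{mu} showed that this H\"older continuity fails for almost every rotation number. Some arithmetic restriction is therefore necessary in Theorem~\ref{main}. Our proof does not decide whether \eqref{disp} holds for all rotation numbers of bounded type.

\end{document}
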